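# Uniqueness of the canonical optimal map for the ∞-Wasserstein distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Champion, De Pascale and Juutinen (2008) identified the infinitely cyclically monotone plans as the natural solutions of the $L^\infty$ optimal transport problem. They proved uniqueness for atomic targets and left the general case open. We prove uniqueness for every target measure, in every dimension, provided the source gives no mass to Lipschitz hypersurfaces. No compactness or moment assumption is needed. Consequently, the optimal maps for the costs $|x-y|^p$ converge as $p\to\infty$, and the limit is stable under perturbation of the marginals. The theorem also holds for Riemannian distances, and it holds for a norm exactly when the norm is strictly convex. The proof uses a calibration condition that resembles the duality between maxima over balls and random walks that Bungert and Schmitt developed for the adversarial total variation.

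## 1. Introduction

Let $X$ be an open subset of $\mathbb R^d$, let $Y$ be a Polish space, and let $c:X\times Y\to\mathbb R$ be continuous. Given Borel probability measures $\mu$ on $X$ and $\nu$ on $Y$, write $\Pi(\mu,\nu)$ for the set of their couplings, or *plans*. The $L^\infty$ transport problem is to minimise
$$C_\infty(\gamma)=\gamma\text{-}\operatorname{ess\,sup}c=\sup_{\operatorname{spt}\gamma}c\qquad\text{over }\gamma\in\Pi(\mu,\nu).$$
For $c(x,y)=|x-y|$, the minimum is the distance $W_\infty(\mu,\nu)$.

Minimisers are usually far from unique, because $C_\infty$ sees only the largest cost. Champion, De Pascale and Juutinen [7] therefore introduced two stronger notions.

A plan $\gamma$ is **restrictable** if every nonzero measure $\gamma'\le\gamma$, once normalised, is optimal between its own marginals. This is the analogue of an absolute minimiser in the $L^\infty$ calculus of variations.

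A set $\Gamma\subset X\times Y$ is **infinitely cyclically monotone (ICM)** if
$$\max_{0\le i\le n}c(x_i,y_i)\le\max_{0\le i\le n}c(x_{i+1},y_i),\qquad x_{n+1}:=x_0,\tag{1}$$
for all $n$ and all $(x_0,y_0),\dots,(x_n,y_n)\in\Gamma$. A plan is ICM if it is concentrated on an ICM set. By continuity of $c$, this is equivalent to its support being ICM.

The question is whether these conditions select a single plan.

### Previous results

- For the Euclidean distance and compactly supported marginals, [7] shows that ICM plans exist, that they are exactly the restrictable plans, and that they include all cluster points of $W_p$-optimal plans as $p\to\infty$. If $\mu$ is absolutely continuous, they are induced by maps. Uniqueness is proved there only for atomic targets.
- Jylhä [9] extended the existence of maps to strictly quasiconvex costs $h(y-x)$ and to sources that vanish on Lipschitz hypersurfaces. He showed that two ICM maps agree on the preimage of each atom of $\nu$. Brizzi, De Pascale and Kausamo [5] obtained the corresponding results for quasiconvex costs satisfying a twist condition.
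- On the line, the ICM plan is the monotone rearrangement. Using the duality of Barron, Bocea and Jensen [1], De Pascale and Louet [8] showed in that case that every optimal plan agrees with it on the points it moves by the maximal distance.
- Brizzi, Carlier and De Pascale [4] proved that cluster points of an entropic approximation are ICM. For the cost $-x\cdot y$, the recent preprint [12] constructs a quasiconvex potential for each restrictable plan.

To my knowledge, uniqueness for the Euclidean distance in dimension $d\ge2$ was open even for two smooth densities, and so was convergence of the full family of $W_p$-optimal maps. The usual argument averages two solutions and uses that the average must again be induced by a map. It does not apply here, since there is no a priori reason for an average of ICM plans to be ICM.

### New results

A *cone* with axis $e$ is a set
$$K=\{v\in\mathbb R^d:\ |v|<r,\ v\cdot e>\theta|v|\},\qquad |e|=1,\quad r>0,\quad 0<\theta<1.$$
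A *Lipschitz hypersurface* is the graph of a Lipschitz function over some hyperplane. We make two assumptions.

**(H)** For every $x\in X$ and all distinct $y,y'\in Y$, there is a cone $K$ with $x\pm K\subset X$ such that
$$\max\{c(x+v,y),\,c(x-v,y')\}<\max\{c(x,y),\,c(x,y')\}\qquad\text{for all }v\in K.$$

**(M)** The measure $\mu$ vanishes on every Lipschitz hypersurface.

We also allow $X$ to be a smooth manifold with a fixed countable atlas. In that case (H), (M) and Lipschitz hypersurfaces are read in the charts.

Absolutely continuous measures satisfy (M). Section 2 verifies (H) for the Euclidean distance, all strictly convex norms, the continuous costs of [9] and [5], and the distance of any complete connected Riemannian manifold.

**Theorem 1.** *Assume (H) and (M), and let $\nu$ be any Borel probability measure on $Y$.*

1. *There is exactly one ICM plan $\gamma_\infty\in\Pi(\mu,\nu)$. It has the form $(\mathrm{id},T)_\#\mu$ for a Borel map $T$.*
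2. *The plan $\gamma_\infty$ minimises $C_\infty$, and it is the only restrictable plan.*
3. *Every minimiser of $C_\infty$ coincides with $\gamma_\infty$ on $A\times Y$, where $A=\{x:c(x,T(x))=C_\infty(\gamma_\infty)\}$.*

Part 1 is the $L^\infty$ counterpart of McCann's existence and uniqueness theorem for cyclically monotone maps [10].

**Theorem 2.** *In the setting of Theorem 1, let $\gamma_n$ be probability measures on $X\times Y$ whose marginals converge weakly to $\mu$ and $\nu$. Assume one of the following:*

- *every $\gamma_n$ is ICM;*
- *$c\ge0$, $p_n\to\infty$, and $\gamma_n$ minimises $\int c^{p_n}\,d\gamma$ among plans with its own marginals, with finite minimum.*

*Then:*

1. *$\gamma_n\to\gamma_\infty$ weakly. If $\gamma_n=(\mathrm{id},T_n)_\#\mu$, then $T_n\to T$ in $\mu$-measure.*
2. *If $Y$ is compact, there are a countable union $N$ of Lipschitz hypersurfaces and a representative of $T$, both independent of $(\gamma_n)$, such that*
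$$(x_n,y_n)\in\operatorname{spt}\gamma_n,\quad x_n\to x\in\operatorname{spt}\mu\setminus N\quad\Longrightarrow\quad y_n\to T(x).$$

For example, let $\mu,\nu$ be compactly supported in $\mathbb R^d$, with $\mu$ satisfying (M). Taking $Y=\operatorname{spt}\nu$, we find that the $W_p$-optimal maps converge $\mu$-almost everywhere to $T$ along every sequence $p\to\infty$.

Section 7 shows that strict convexity of a norm is necessary for Theorem 1, and that (M) is the exact condition on the source in the Euclidean plane.

### Method

Bungert and Schmitt [6] dualise the adversarial total variation through the identity
$$\int\max_{\overline B_t(x)}u\,d\rho(x)=\max_{m}\iint u(y)\,dm_x(y)\,d\rho(x).\tag{2}$$
Here $u$ is continuous and $m$ ranges over random walks with $\operatorname{spt}m_x\subset\overline B_t(x)$. A walk attains the maximum precisely when it jumps to maximisers of $u$. Moreover, the double integral depends on the walk only through its *nonlocal divergence*, which up to scaling is the difference of the two marginals of $\rho(dx)\,m_x(dy)$.

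Our argument resembles this duality, read in the opposite direction. A plan is a random walk, and we construct functions for which it is a maximising walk. Write
$$B_t(x)=\{y\in Y:c(x,y)\le t\}.$$

**Definition.** A set $G\subset X\times Y$ is **calibrated** if for every $(a,b)\in G$, with $t=c(a,b)$, there is a closed set $F\subset Y$ such that
$$F\cap B_t(a)=\{b\},\tag{C1}$$
$$\mathbf 1_F(y)=\max_{B_t(x)}\mathbf 1_F\qquad\text{for all }(x,y)\in G\text{ with }y\in B_t(x).\tag{C2}$$
We call $F$ a *calibrating set* for $(a,b)$. A plan is calibrated if it is concentrated on a calibrated Borel set.

Condition (C2) is the optimality condition of (2), for $u=\mathbf 1_F$ and for the steps of cost at most $t$. Condition (C1) says that the maximiser seen from $a$ is unique.

We show that ICM plans are calibrated. The difference of two plans with the same marginals is divergence-free, so it generates a stationary walk. Recurrence of this walk is incompatible with (C1) and (C2) unless the plans coincide.

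Three further ingredients have precedents. The cone argument of Section 3 is a version of those in [7, 9, 5]. The chains of Section 4 are in the spirit of Rockafellar's construction of potentials and of the preorders in [3]. Beiglböck [2] used ergodic theory to compare two plans for integral costs.

## 2. Costs satisfying (H)

Call $K$ a *descent cone* at $(x,y)$ if $x+K\subset X$ and $c(x+v,y)<c(x,y)$ for all $v\in K$.

**Strictly quasiconvex costs.** Let $c(x,y)=h(y-x)$ on $\mathbb R^d\times\mathbb R^d$, where $h$ is continuous and
$$h((1-s)a+sb)<\max\{h(a),h(b)\}\qquad(a\ne b,\ 0<s<1).$$
This includes every strictly convex norm.

Given $x$ and $y\ne y'$, put $a=y-x$, $b=y'-x$, $v_0=(a-b)/2$ and $t=\max\{h(a),h(b)\}$. Choose $0<\rho<|v_0|$ so that $h<t$ on the ball of radius $\rho$ about $(a+b)/2$. If $|w-v_0|<\rho$, then $a-w$ and $b+w$ lie in that ball. Hence
$$h(a-sw)<t,\qquad h(b+sw)<t\qquad(0<s<1).$$
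The set of these vectors $sw$ contains a cone, which proves (H).

**A twist criterion.** Suppose that, whenever $y$ is not the unique minimiser of $c(x,\cdot)$, there is a unit vector $n(x,y)$ such that every unit vector $e$ with $e\cdot n(x,y)<0$ is the axis of a descent cone at $(x,y)$. Suppose also that
$$y\ne y',\quad c(x,y)=c(x,y')\quad\Longrightarrow\quad n(x,y)\ne n(x,y').$$
Then (H) holds.

Indeed, if $c(x,y)>c(x,y')$, a sufficiently short descent cone at $(x,y)$ works by continuity. The reverse inequality is symmetric. If the costs are equal, let $n,n'$ be the two vectors and set $e=(n'-n)/|n'-n|$. Then $e\cdot n<0$ and $(-e)\cdot n'<0$, so a sufficiently short and narrow cone with axis $e$ works.

If a function $g$ touches $c(\cdot,y)$ from above at $x$ and is differentiable there with $\nabla g(x)\ne0$, then $n=\nabla g(x)/|\nabla g(x)|$ has the required descent property.

The criterion covers the costs of [5]. There $c\ge0$, each $c(x,\cdot)$ has exactly one zero, and $c(\cdot,y)$ is strictly quasiconvex with $C^1$ sublevel sets at positive levels. Take $n$ to be the outer normal to the sublevel set. The displayed implication is then the twist condition assumed in [5].

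**Riemannian distances.** Let $X=Y$ be a complete connected Riemannian manifold, and let $c=\operatorname{dist}$. For $x\ne y$, choose a minimising unit-speed geodesic from $x$ to $y$, with initial velocity $\xi$. Let $z\ne x$ be a point on it close to $x$.

The function $\operatorname{dist}(\cdot,z)+\operatorname{dist}(z,y)$ is smooth near $x$, touches $c(\cdot,y)$ from above at $x$, and has Riemannian gradient $-\xi$ there. Distinct points at the same distance from $x$ give distinct unit vectors $\xi$. The corresponding differentials are not positive multiples of each other, so the criterion applies in every chart.

## 3. An exchange lemma

Fix a countable family $\mathcal K$ of cones such that every cone contains a member of $\mathcal K$. Call a countable union of Lipschitz hypersurfaces *thin*. Thin sets are Borel, and they are $\mu$-null under (M).

**Lemma 3.** *For every set $E\subset\mathbb R^d\times Y$ there is a thin set $N(E)$ with the following property. If $(x,y)\in E$, $x\notin N(E)$ and $K$ is any cone, then $(x,y)$ is a limit of points $(\tilde x,\tilde y)\in E$ with $\tilde x\in x+K$.*

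*Proof.* For $V$ in a countable base of $Y$, let $A_V$ be the projection of $E\cap(\mathbb R^d\times V)$ onto $\mathbb R^d$. For $K\in\mathcal K$, put
$$Z_{V,K}=\{x\in A_V:\ (x+K)\cap A_V=\emptyset\}.$$
If the conclusion fails at $(x,y)\in E$ for some cone, then $x$ belongs to one of these countably many sets. It therefore suffices to cover each $Z_{V,K}$ by a thin set.

Let $K$ have parameters $e,r,\theta$. If $x,x'\in Z_{V,K}$, then neither $x-x'$ nor $x'-x$ lies in $K$. When $|x-x'|<r$, this gives $|(x-x')\cdot e|\le\theta|x-x'|$, and hence
$$|(x-x')\cdot e|\le\frac{\theta}{\sqrt{1-\theta^2}}\,\big|\operatorname{proj}_{e^\perp}(x-x')\big|.$$
Thus every subset of $Z_{V,K}$ of diameter less than $r$ lies in a Lipschitz graph over $e^\perp$. Countably many such subsets cover $Z_{V,K}$. ∎

**Lemma 4.** *Assume (H), and let $\Gamma\subset X\times Y$. There is a thin set $N$ such that, whenever $(x,y)\in\Gamma$, $x\notin N$ and $y'\in Y\setminus\{y\}$, the point $(x,y)$ is a limit of points $(\tilde x,\tilde y)\in\Gamma$ satisfying*
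$$c(\tilde x,y')<\max\{c(x,y),\,c(x,y')\},\tag{E1}$$
$$c(x,\tilde y)<\max\{c(\tilde x,\tilde y),\,c(x,y')\}.\tag{E2}$$

*Proof.* The statement is local in $x$. By working in each chart, we may assume $X\subset\mathbb R^d$. Let $\Gamma_K$ be the set of points of $\Gamma$ at which $K$ is a descent cone, and define
$$N=N(\Gamma)\cup\bigcup_{K\in\mathcal K}N(\Gamma_K).$$
Given $x,y,y'$ as in the statement, choose $K\in\mathcal K$ as in (H). Then (E1) holds for every $\tilde x\in x-K$.

Suppose $c(x,y)<c(x,y')$. Apply Lemma 3 to $\Gamma$ and the cone $-K$. For $\tilde y$ close to $y$ we have $c(x,\tilde y)<c(x,y')$, which gives (E2).

Suppose instead $c(x,y)\ge c(x,y')$. Then (H) shows that $(x,y)\in\Gamma_K$. Apply Lemma 3 to $\Gamma_K$ and $-K$. The approximating points satisfy $(\tilde x,\tilde y)\in\Gamma_K$ and $x\in\tilde x+K$. Hence $c(x,\tilde y)<c(\tilde x,\tilde y)$, which gives (E2). ∎

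## 4. ICM plans are calibrated

**Proposition 5.** *Assume (H). Let $\Gamma$ be ICM, and let $N$ be given by Lemma 4. Then $G=\Gamma\setminus(N\times Y)$ is calibrated. In particular, under (M), every ICM plan in $\Pi(\mu,\nu)$ is calibrated.*

*Proof.* Fix $(a,b)\in G$ and put $t=c(a,b)$. A *chain* is a finite sequence $(x_0,y_0),\dots,(x_n,y_n)$ in $\Gamma$, with $n\ge0$, such that
$$(x_0,y_0)=(a,b),\qquad c(x_{i+1},y_i)<t\quad(0\le i<n).$$
Let $F$ be the closure of the set of all final targets $y_n$ of chains. Then $b\in F$. We also have the following extension property:

(∗) *If $z\in F$, $(\tilde x,\tilde y)\in\Gamma$ and $c(\tilde x,z)<t$, then $(\tilde x,\tilde y)$ is the last term of a chain.*

Indeed, by continuity some chain has a final target $y_n$ with $c(\tilde x,y_n)<t$, and we append $(\tilde x,\tilde y)$ to it.

*Proof of (C2).* Let $(x,y)\in G$ with $c(x,y)\le t$, and suppose there is $y'\in F\cap B_t(x)$. We must show that $y\in F$, and we may assume $y'\ne y$. By (E1), the point $(x,y)$ is a limit of points $(\tilde x,\tilde y)\in\Gamma$ with $c(\tilde x,y')<t$. By (∗), each such $\tilde y$ belongs to $F$. Since $F$ is closed, $y\in F$.

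*Proof of (C1).* Suppose $y'\in F\cap B_t(a)$ and $y'\ne b$. Lemma 4, applied at $(a,b)$, gives $(\tilde x,\tilde y)\in\Gamma$ with
$$c(\tilde x,y')<t,\qquad c(a,\tilde y)<s:=\max\{t,\,c(\tilde x,\tilde y)\}.$$
By (∗), there is a chain ending at $(\tilde x,\tilde y)$. For this chain, the left side of (1) is at least $s$. Every term on the right side is less than $s$, including the closing term $c(a,\tilde y)$. This contradicts the ICM property. ∎

## 5. Calibrated plans are unique

This section uses only that $X,Y$ are Polish and that $c$ is continuous.

Let $\gamma^0,\gamma^1\in\Pi(\mu,\nu)$. Disintegrate them as random walks, $\gamma^i(dx,dy)=\mu(dx)\,m^i_x(dy)$. On $\Omega=X\times Y\times Y$, define
$$\lambda(dx,dy,dy')=\mathbf 1_{\{y\ne y'\}}\,\mu(dx)\,m^0_x(dy)\,m^1_x(dy').\tag{3}$$

**Lemma 6.** *If $\lambda\ne0$, there is a random sequence*
$$\omega_k=(x_k,y_k,y_{k+1}),\qquad k\in\mathbb Z,$$
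*in which every $\omega_k$ has law $\lambda/\lambda(\Omega)$, and which almost surely has the following recurrence property. Every neighbourhood of every $\omega_i$ contains $\omega_k$ for infinitely many positive $k$ and infinitely many negative $k$.*

*Proof.* Without the indicator in (3), the second and third marginals are both $\nu$. Removing $\{y=y'\}$ subtracts the same measure from each. So $\lambda$ has equal second and third marginals; that is, the flux from $y$ to $y'$ is divergence-free.

Normalise $\lambda$, and let $\sigma$ be this common marginal. Disintegrate $\lambda=\int\lambda_z\,d\sigma(z)$ with respect to the second coordinate. Since the third marginal is also $\sigma$, the Markov kernel $(x,y,y')\mapsto\lambda_{y'}$ on $\Omega$ preserves $\lambda$. Let $(\omega_k)_{k\in\mathbb Z}$ be the associated stationary chain. Almost surely, the third coordinate of $\omega_k$ equals the second coordinate of $\omega_{k+1}$ for all $k$.

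Finally, apply Poincaré's recurrence theorem to the shift and its inverse, with the events $\{\omega_i\in O\}$, where $i\in\mathbb Z$ and $O$ ranges over a countable base of $\Omega$. ∎

**Proposition 7.** *If $\gamma^0,\gamma^1\in\Pi(\mu,\nu)$ are calibrated, then they are equal and are induced by a Borel map.*

*Proof.* Let $G^0,G^1$ be calibrated Borel sets carrying the two plans. Suppose $\lambda\ne0$. Fix a recurrent realisation of the sequence in Lemma 6 such that, for all $k$,
$$(x_k,y_k)\in G^0,\qquad (x_k,y_{k+1})\in G^1,\qquad y_k\ne y_{k+1}.$$
Put
$$\tau_k=\max\{c(x_k,y_k),\,c(x_k,y_{k+1})\}.$$

If $F$ is a calibrating set for a pair of $G^0$ of cost $t$, then (C2) gives
$$\tau_k\le t,\quad y_{k+1}\in F\quad\Longrightarrow\quad y_k\in F.\tag{4}$$
If $F$ is a calibrating set for a pair of $G^1$ of cost $t$, it gives
$$\tau_k\le t,\quad y_k\in F\quad\Longrightarrow\quad y_{k+1}\in F.\tag{5}$$

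**Case 1: $\tau_k\le\tau_0$ for all $k$.** Put $t=\tau_0$.

Suppose $c(x_0,y_0)=t$, and let $F$ be a calibrating set for $(x_0,y_0)\in G^0$. By (4), $y_k\in F$ for all $k\le0$. By recurrence, $y_1$ lies in the closure of these points, so $y_1\in F$. Since $c(x_0,y_1)\le t$, condition (C1) forces $y_1=y_0$, a contradiction.

Otherwise $c(x_0,y_1)=t$. Let $F$ be a calibrating set for $(x_0,y_1)\in G^1$. By (5), $y_k\in F$ for all $k\ge1$. Recurrence gives $y_0\in F$, which again contradicts (C1).

**Case 2: $\tau_j>\tau_0$ for some $j$.** By continuity, there are neighbourhoods $U,V,V'$ of $x_0,y_0,y_1$ such that $c<\tau_j$ on $U\times(V\cup V')$. By recurrence, there are integers $p<j<q$ with $\omega_p,\omega_q\in U\times V\times V'$. Thus
$$\max\{\tau_p,\ \tau_q,\ c(x_q,y_p),\ c(x_p,y_{q+1})\}<\tau_j.\tag{6}$$
Choose $n$ maximising $\tau_k$ over $p\le k\le q$, and put $t=\tau_n\ge\tau_j$. By (6), $p<n<q$.

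Suppose $c(x_n,y_n)=t$, and let $F$ be a calibrating set for $(x_n,y_n)\in G^0$. By (4),
$$y_n,\ y_{n-1},\ \dots,\ y_p\in F.$$
By (6), both $y_p$ and $y_q$ belong to $B_t(x_q)$. Applying (C2) to $(x_q,y_q)\in G^0$ gives $y_q\in F$. Using (4) again,
$$y_q,\ y_{q-1},\ \dots,\ y_{n+1}\in F.$$
Hence $y_{n+1}\in F\cap B_t(x_n)=\{y_n\}$, a contradiction.

Otherwise $c(x_n,y_{n+1})=t$. Let $F$ be a calibrating set for $(x_n,y_{n+1})\in G^1$. By (5), $y_{n+1},\dots,y_{q+1}\in F$. By (6), both $y_{q+1}$ and $y_{p+1}$ belong to $B_t(x_p)$, so (C2) at $(x_p,y_{p+1})\in G^1$ gives $y_{p+1}\in F$. By (5), $y_{p+1},\dots,y_n\in F$. Hence $y_n\in F\cap B_t(x_n)=\{y_{n+1}\}$, a contradiction.

Both cases are impossible, so $\lambda=0$. For $\mu$-almost every $x$, the product $m_x^0\otimes m_x^1$ is therefore concentrated on the diagonal. This forces $m_x^0=m_x^1=\delta_{T(x)}$ for some point $T(x)$. The map $T$ can be taken Borel because the kernels are Borel. ∎

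## 6. Proofs of the main theorems

**Lemma 8.** *Let $(\gamma_n)$ satisfy either of the two alternatives in Theorem 2. Then*
$$L=\{\lim z_n:\ z_n\in\operatorname{spt}\gamma_n,\ (z_n)\text{ convergent}\}$$
*is ICM. If $\gamma_n\to\gamma$ weakly, then $\operatorname{spt}\gamma\subset L$.*

*Proof.* Under the first alternative, pass to the limit in (1).

Under the second, we use the standard fact that an optimal plan of finite cost, for a continuous nonnegative cost function, has cyclically monotone support [11, Theorem 5.10]. Thus any $k$ points of $\operatorname{spt}\gamma_n$, indexed cyclically, satisfy
$$\sum_i c(x_i,y_i)^{p_n}\le\sum_i c(x_{i+1},y_i)^{p_n}.$$
It follows that $\max_i c(x_i,y_i)\le k^{1/p_n}\max_i c(x_{i+1},y_i)$. Let $n\to\infty$ with $k$ fixed.

For the last assertion, every open neighbourhood of a point of $\operatorname{spt}\gamma$ has positive $\gamma_n$-measure for all large $n$. ∎

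### Proof of Theorem 1

By Propositions 5 and 7, there is at most one ICM plan, and it is induced by a Borel map.

*Existence and optimality.* Let $\gamma\in\Pi(\mu,\nu)$ be arbitrary. By the law of large numbers, there are points $(a_i,b_i)\in\operatorname{spt}\gamma$ whose empirical measures converge weakly to $\gamma$. Among all matchings of $a_1,\dots,a_n$ with $b_1,\dots,b_n$, choose one whose list of costs, sorted in decreasing order, is lexicographically smallest. Let $\gamma_n$ be the uniform measure on its pairs. Then $C_\infty(\gamma_n)\le C_\infty(\gamma)$.

The plan $\gamma_n$ is ICM. Otherwise some cycle of matched pairs has largest cost $t$, while all its cross costs $c(x_{i+1},y_i)$ are less than $t$. Deleting loops, we may assume that its pairs are distinct and still include one of cost $t$. Rematching along the cycle removes a cost equal to $t$ and introduces only smaller costs. This contradicts lexicographic minimality.

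The marginals of $\gamma_n$ converge to $\mu$ and $\nu$, so a subsequence converges weakly to some $\bar\gamma\in\Pi(\mu,\nu)$. By Lemma 8, $\bar\gamma$ is ICM and $C_\infty(\bar\gamma)\le C_\infty(\gamma)$. This proves part 1. By uniqueness, $\bar\gamma=\gamma_\infty$ for every choice of $\gamma$, so $\gamma_\infty$ is optimal.

*Restrictability.* Any nonzero $\gamma'\le\gamma_\infty$, once normalised, is ICM and has a first marginal satisfying (M). It is therefore optimal by what we have just proved.

Conversely, suppose $\gamma\in\Pi(\mu,\nu)$ is not ICM. Choose finitely many points of its support and a number $r$ with
$$\max_i c(x_{i+1},y_i)<r<\max_i c(x_i,y_i).$$
Choose open neighbourhoods $U_i\ni x_i$ and $V_i\ni y_i$ such that $c<r$ on $U_{i+1}\times V_i$. Let $\eta_i$ be the normalised restriction of $\gamma$ to $U_i\times V_i$, with marginals $\mu_i,\nu_i$.

For small $\varepsilon>0$, the measure $\varepsilon\sum_i\eta_i$ is at most $\gamma$ and has supremal cost greater than $r$. The measure $\varepsilon\sum_i\mu_{i+1}\otimes\nu_i$ has the same marginals and supremal cost at most $r$. So $\gamma$ is not restrictable. This proves part 2.

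*Points of maximal cost.* Put $t=C_\infty(\gamma_\infty)$. We may assume $t<\infty$, since otherwise $A$ is empty. In (3), take $\gamma^0=\gamma_\infty$ and let $\gamma^1$ be any minimiser. If the two plans differ on $A\times Y$, then $\lambda(A\times Y\times Y)>0$.

Lemma 6 then gives a recurrent realisation with $c(x_0,y_0)=t$ and with $(x_k,y_k)\in G^0$, $y_k\ne y_{k+1}$ and $\tau_k\le t$ for all $k$. The first argument in Case 1 of Proposition 7 uses only the calibration of $\gamma^0$, and it gives a contradiction. This proves part 3. ∎

Propositions 5 and 7 also give a dual characterisation: *a plan in $\Pi(\mu,\nu)$ equals $\gamma_\infty$ if and only if it is calibrated.*

### Proof of Theorem 2

*Part 1.* The sequence $(\gamma_n)$ is tight because its marginals converge. Every cluster point belongs to $\Pi(\mu,\nu)$ and is ICM by Lemma 8. Theorem 1 gives $\gamma_n\to\gamma_\infty$.

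Suppose $\gamma_n=(\mathrm{id},T_n)_\#\mu$, and fix $\varepsilon,\delta>0$. By Lusin's theorem, $T$ is continuous on a compact set $C$ with $\mu(C)>1-\delta$. The set
$$\{(x,y):x\in C,\ d_Y(y,T(x))\ge\varepsilon\}$$
is closed and $\gamma_\infty$-null. The portmanteau theorem gives $\limsup_n\mu\{d_Y(T_n,T)\ge\varepsilon\}\le\delta$. Hence $T_n\to T$ in measure.

*Part 2.* Let $\Gamma=\operatorname{spt}\gamma_\infty$, and take $N$ from Lemma 4. We claim that
$$(x,y)\in\Gamma,\quad x\notin N,\quad y'\ne y\quad\Longrightarrow\quad\Gamma\cup\{(x,y')\}\text{ is not ICM}.\tag{7}$$
Take $(\tilde x,\tilde y)$ from Lemma 4, sufficiently close to $(x,y)$. Then
$$c(\tilde x,y')<\max\{c(\tilde x,\tilde y),\,c(x,y')\}.$$
This follows from (E1) if $c(x,y')\ge c(x,y)$, and from continuity otherwise. Together with (E2), it shows that the two pairs $(x,y')$ and $(\tilde x,\tilde y)$ violate (1). This proves (7).

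Since $Y$ is compact, the projection of $\Gamma$ to $X$ is closed, so it contains $\operatorname{spt}\mu$. By (7), the fibre of $\Gamma$ over each $x\in\operatorname{spt}\mu\setminus N$ is a single point. Take this point as $T(x)$.

Now let $(x_n,y_n)$ be as in the statement, and suppose $y_n\to y'$ along a subsequence. Lemma 8, applied to that subsequence, shows that $\Gamma\cup\{(x,y')\}$ is ICM. By (7), $y'=T(x)$. Compactness of $Y$ gives $y_n\to T(x)$. ∎

### Two consequences

*Bottleneck matchings.* Lexicographic bottleneck matchings are ICM, as shown in the proof of Theorem 1. Hence such matchings between $n$ independent samples from $\mu$ and $n$ independent samples from $\nu$ converge weakly to $\gamma_\infty$, almost surely.

*Entropic approximation.* Let $\mu,\nu$ be compactly supported in $\mathbb R^d$, let $c\ge1$ be continuous, and fix $\varepsilon>0$. Let $\gamma_{p,\varepsilon}$ minimise
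$$\int c^p\,d\gamma+\varepsilon H(\gamma\,|\,\mu\otimes\nu)$$
over $\Pi(\mu,\nu)$, where $H$ is relative entropy. It is proved in [4, Section 4] that every weak cluster point as $p\to\infty$ is ICM. Under (H) and (M), Theorem 1 therefore shows that the whole family converges to $\gamma_\infty$. This convergence is a standing assumption in the large deviations analysis of [4, Section 5.3].

## 7. Sharpness

**Proposition 9.** *Let $c(x,y)=\|y-x\|$ for a norm on $\mathbb R^d$. ICM plans are unique for every absolutely continuous $\mu$ and every $\nu$ if and only if the norm is strictly convex.*

*Proof.* Sufficiency follows from Section 2 and Theorem 1.

Conversely, suppose the unit sphere contains a segment $[a-e,a+e]$ with $e\ne0$. Choose a linear functional $\ell\le\|\cdot\|$ with $\ell(a)=1$. Then $\ell(e)=0$. Let $Q$ be a cube in $e^\perp$, and let $\mu$ be uniform on $\{se+w:|s|\le\frac12,\ w\in Q\}$. The two distinct maps
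$$T_\pm(se+w)=a\pm se+w$$
push $\mu$ to the same measure. Every pair $(x,y)$ in either graph satisfies $\|y-x\|=\ell(y-x)=1$. For a cycle of $k$ such pairs,
$$\max_i\|y_i-x_{i+1}\|\ge\frac1k\sum_i\ell(y_i-x_{i+1})=\frac1k\sum_i\ell(y_i-x_i)=1.$$
So both plans are ICM. ∎

Assumption (M) cannot be dropped from the uniqueness statement for the Euclidean distance when $d\ge2$. If $\mu$ is concentrated on a hyperplane $e^\perp$ and $\nu=\frac12(\delta_e+\delta_{-e})$, the cost depends only on $x$, so every plan is ICM. In the plane, (M) is exactly the condition under which Theorem 1(1) holds for all targets.

**Proposition 10.** *Let $c(x,y)=|x-y|$ on $\mathbb R^2$. If $\mu$ gives positive mass to a Lipschitz graph, then some ICM plan with first marginal $\mu$ is not induced by a map.*

*Proof.* After a rotation, write the graph as $\{(s,f(s)):s\in\mathbb R\}$. Choose $\kappa>0$ with $\kappa\operatorname{Lip}(f)<1$, and put $a_\pm=(1,\pm\kappa)/\sqrt{1+\kappa^2}$. The functions $g_\pm(s)=a_\pm\cdot(s,f(s))$ are increasing homeomorphisms of $\mathbb R$. Define
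$$u_\pm(x)=g_\pm^{-1}(a_\pm\cdot x),\qquad u=\max\{u_+,u_-\},$$
$$\Gamma=\{(x,x+a_\sigma):\ \sigma\in\{+,-\},\ u_\sigma(x)=u(x)\}.$$

Every pair in $\Gamma$ has cost $1$. Given a cycle in $\Gamma$, choose $i$ maximising $u(x_i)$, and write $y_i=x_i+a_\sigma$. Then
$$u_\sigma(x_i)=u(x_i)\ge u(x_{i+1})\ge u_\sigma(x_{i+1}),$$
so $a_\sigma\cdot(x_i-x_{i+1})\ge0$. It follows that $|y_i-x_{i+1}|\ge a_\sigma\cdot(y_i-x_{i+1})\ge1$. Thus $\Gamma$ is ICM.

Distribute the mass at each $x$ uniformly over the one or two points of its fibre in $\Gamma$. On the given graph, $u_+=u_-$, so the fibre has two points. The resulting ICM plan splits mass on a set of positive $\mu$-measure. ∎

## References

[1] E. N. Barron, M. Bocea, R. R. Jensen, *Duality for the $L^\infty$ optimal transport problem*, Trans. Amer. Math. Soc. 369 (2017).

[2] M. Beiglböck, *Cyclical monotonicity and the ergodic theorem*, Ergodic Theory Dynam. Systems 35 (2015).

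[3] S. Bianchini, L. Caravenna, *On the extremality, uniqueness and optimality of transference plans*, Bull. Inst. Math. Acad. Sin. (N.S.) 4 (2009).

[4] C. Brizzi, G. Carlier, L. De Pascale, *Entropic approximation of ∞-optimal transport problems*, Appl. Math. Optim. 90 (2024), Paper 10. arXiv:2302.11896.

[5] C. Brizzi, L. De Pascale, A. Kausamo, *$L^\infty$-optimal transport for a class of strictly quasiconvex cost functions*, J. Math. Anal. Appl. 527 (2023), 127331. arXiv:2104.08074.

[6] L. Bungert, L. Schmitt, *Duality for the adversarial total variation*, arXiv:2604.18540 (2026).

[7] T. Champion, L. De Pascale, P. Juutinen, *The ∞-Wasserstein distance: local solutions and existence of optimal transport maps*, SIAM J. Math. Anal. 40 (2008), 1–20.

[8] L. De Pascale, J. Louet, *A study of the dual problem of the one-dimensional $L^\infty$-optimal transport problem with applications*, J. Funct. Anal. 276 (2019). arXiv:1704.02730.

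[9] H. Jylhä, *The $L^\infty$ optimal transport: infinite cyclical monotonicity and the existence of optimal transport maps*, Calc. Var. Partial Differential Equations 52 (2015), 303–326.

[10] R. J. McCann, *Existence and uniqueness of monotone measure-preserving maps*, Duke Math. J. 80 (1995), 309–323.

[11] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.

[12] *The quasi-convex Rockafellar theorem*, preprint, arXiv:2610.20542 (2026).
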